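# No strong solutions for the nondegenerate stochastic heat equation below Hölder exponent 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma<3/4$ we exhibit $\gamma$-Hölder coefficients $\sigma$, arbitrarily close to the constant $1$, for which the white-noise equation $\partial_tu=\frac12\Delta u+\sigma(u)\dot W$ has no strong solution from any bounded continuous initial condition. Thus uniform nondegeneracy does not lower the threshold $3/4$ for pathwise uniqueness. The proof combines coupling of noise with a multiscale martingale argument. The latter also shows that the uniqueness threshold $\frac12+\frac\alpha4$ for Riesz noise is sharp in every dimension.

## 1. Introduction

Consider
$$\partial_tu=\tfrac12\Delta u+\sigma(u)\dot W,\qquad u(0,\cdot)=u_0, \tag{1}$$
with $u_0$ deterministic, bounded and continuous. The Gaussian noise $W$ has brackets $\langle W(f),W(g)\rangle_t=t\,(f,g)_*$. We treat two cases.

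* **White noise** on $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$: $(f,g)_*=\int fg$. Here we put $d=\alpha=1$.
* **Riesz noise** on $\mathbb R^d$: $(f,g)_*=\iint f(x)g(y)|x-y|^{-\alpha}dx\,dy$, with $0<\alpha<2\wedge d$.

A *solution* is a continuous adapted mild solution on some filtered probability space on which the future increments of $W$ are independent of the past. It is *strong* if it is adapted to the augmented filtration of $W$. Solutions exist whenever $\sigma$ is continuous with linear growth (see [11, §1] and [13]).

### Previous results

For white noise on $\mathbb R$ and $\gamma$-Hölder $\sigma$, Mytnik and Perkins [12] proved pathwise uniqueness and strong existence when $\gamma>3/4$. Li, Xiong and Yang [9] recently included $\gamma=3/4$.

Mueller, Mytnik and Perkins [11] proved nonuniqueness for $\sigma(z)=|z|^\gamma$, $\gamma<3/4$. Pathwise nonuniqueness among nonnegative solutions was proved with immigration in [2, 3], and very recently for super-Brownian motion in [18]. All these counterexamples rely on a zero of $\sigma$.

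Nondegeneracy does restore uniqueness *in law*. Han proved this on $\mathbb T$ for $\gamma>2/3$ [6], and then for every $\gamma>0$ when $\sigma$ is bounded and bounded away from zero [7, Theorem 1.1]. This leaves the question whether nondegeneracy also gives strong solutions below $3/4$. For scalar SDEs, where the threshold is $1/2$, Barlow [1] answered the analogous question negatively.

For Riesz noise, Rippl and Sturm [15] proved pathwise uniqueness for $\gamma>\frac12+\frac\alpha4$, improving [13] and confirming a conjecture of [12].

To my knowledge, both the nondegenerate white-noise problem and the sharpness of the Riesz threshold were open. We settle both.

### New results

Let $0<\gamma<3/4$. Assume that for some positive constants, and all intervals $J$ with $|J|\le1$,
$$\sigma_-\le\sigma\le\sigma_+,\qquad c_\sigma|J|^\gamma\le\operatorname{osc}_J\sigma\le C_\sigma|J|^\gamma. \tag{2}$$
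An example, verified in §3.1, is
$$\sigma(z)=1+c_0\sum_{k\ge0}2^{-k\gamma}\cos(2^kz),\qquad 0<c_0<1-2^{-\gamma}. \tag{3}$$

**Theorem 1.** *Consider white noise on $\mathbb R$ or $\mathbb T$, and assume (2). Let $(u,W)$ be any solution of (1), and let $v$ be a conditionally independent copy of $u$ given $W$. Then $u$ and $v$ solve (1) with the same noise in a common filtration, and almost surely the open set $\{u\ne v\}$ is dense in space-time.*

*In particular, pathwise uniqueness fails and (1) has no strong solution.*

Theorem 1 has the following consequences.

* With [9]: equation (1) on $\mathbb R$ is strongly solvable for all bounded, uniformly positive $\gamma$-Hölder coefficients **if and only if** $\gamma\ge3/4$.
* With [7]: equation (1) on $\mathbb T$ with coefficient (3) is well posed in law but has no strong solution.
* No approximation computed from the noise converges strongly. Indeed, for every nonempty bounded open space-time set $O$ and every measurable $g$, the triangle inequality gives
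$$\mathbb E\|u-g(W)\|_{L^1(O)}\ge\tfrac12\,\mathbb E\|u-v\|_{L^1(O)}>0.$$

**Theorem 2.** *Consider Riesz noise on $\mathbb R^d$, and let $0<\gamma<\frac12+\frac\alpha4$. Then (1) with $\sigma(z)=|z|^\gamma$ and $u_0=0$ has a solution that is almost surely nonzero on a dense open set. Its paths lie in the class $C(\mathbb R_+,C_{\rm tem})$ used in [15]. Since $u\equiv0$ is also a solution, uniqueness in law and pathwise uniqueness both fail.*

Here $C_{\rm tem}$ is the space of continuous functions of subexponential growth.

### Method

We use the coupling of noise of Müller-Gronbach and Yaroslavtseva [10]: keep the observed part of the noise, resample the rest, and bound the distance between the two solutions from below. In [10] this gives a lower bound on a convergence rate. Here the distance does not vanish even as the resampled part tends to zero, so the solution cannot be a function of the noise. Testing measurability by perturbing the noise also goes back to Tsirelson [16] and Le Jan and Raimond [8].

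The new ingredient is Proposition 3, whose idea is as follows. Suppose the difference of the solutions has typical mass $r^\nu$ at scale $r$. By gambler's ruin, a fluctuation at scale $r/L$ reaches scale $r$ with probability of order $L^{-\nu}$. A parabolic box offers about $L^{d+2}$ attempts to produce such a fluctuation. If $\nu<d+2$, separation therefore propagates through all scales.

## 2. A separation principle

### 2.1. The noise norm

For bounded, compactly supported functions the following hold.

* **(N1)** If $0\le f\le g$, then $\|f\|_*\le\|g\|_*$.
* **(N2)** If $f\ge0$ is supported in a cube of side $r$, then $\|f\|_*^2\ge c\,r^{-\alpha}(\int f)^2$.
* **(N3)** There is $\Lambda<\infty$ such that $|(f,g)_*|\le\frac1{2d+1}\|f\|_*\|g\|_*$ whenever $f,g$ are supported in cubes of side $r$ at distance at least $\Lambda r$.

Only (N3) for Riesz noise needs proof. After scaling and translation, we must bound $\iint f(x)g(y)|z+x-y|^{-\alpha}dx\,dy$, with $f,g$ supported in $[0,1]^d$ and $|z|$ large.

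Take $\chi\in C_c^\infty((-1,2)^d)$ equal to $1$ on $[0,1]^d$. Expand $\chi(x)\chi(y)|z+x-y|^{-\alpha}$ as a Fourier series $\sum c_{kl}e_k(x)e_l(y)$ on $[-1,2]^{2d}$. By smoothness, $|c_{kl}|\le C_m|z|^{-\alpha}(1+|k|+|l|)^{-m}$ for every $m$. Since $\|f\|_*^2=c\int|\hat f(\xi)|^2|\xi|^{\alpha-d}d\xi$, Plancherel and Cauchy–Schwarz give
$$\Big|\int fe_k\Big|=\Big|\int f\chi e_k\Big|\le C(1+|k|)^d\|f\|_*.$$
Summing gives the bound $C|z|^{-\alpha}\|f\|_*\|g\|_*$, which proves (N3).

### 2.2. Statement

A *box of scale $r$* is a set $Q=[s,s+r^2]\times I$, where $I$ is a closed cube of side $r$. It is *dyadic* if $r$ is a power of $2$, $s\in r^2\mathbb Z$, and the corners of $I$ lie in $r\mathbb Z^d$. Write $cI$ for the concentric dilation of $I$, and put
$$Q^+=[s-r^2,s+2r^2]\times3I.$$
Fix a dyadic box $Q_0$ of scale $R\le1/4$ with $Q_0^+\subset\{t>0\}$.

Write $w_t(\varphi)=\int w(t,x)\varphi(x)dx$. Call a pair $(w,a)$ of continuous adapted fields *admissible* if $a$ is bounded below by a positive constant and, for test functions $\varphi$, the processes
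$$M_t(\varphi)=w_t(\varphi)-w_0(\varphi)-\tfrac12\int_0^tw_\tau(\Delta\varphi)\,d\tau$$
are local martingales with $d\langle M(\varphi),M(\psi)\rangle_t=(a_t\varphi,a_t\psi)_*\,dt$. For a product set $Q=[s,s']\times I$ define
$$m(Q)=\iint_Q|w|,\qquad A(Q)=\int_s^{s'}\|a_t1_I\|_*^2\,dt.$$

**Proposition 3.** *Let $d+1<\nu<d+2$. There are $\delta,q\in(0,1)$, depending only on $d,\alpha,\nu$, with the following property. Let $(w,a)$ be admissible and let $r_0\le R$ be a power of $2$. Let $G$ be an event on which every dyadic box $Q\subset Q_0$ of scale $r\le r_0$ satisfies*
$$\delta r^{2+\nu}\le m(Q)\le\delta^{-1}r^{2+\nu}\quad\Longrightarrow\quad A(Q^+)\ge r^{2\nu}. \tag{C}$$
*Then*
$$\mathbb P\big(G,\ m(Q_0)<\delta r_0^{2+\nu},\ A(Q_0^+)<r_0^{2\nu}\big)\le(1-q)^{(R/r_0)^2}. \tag{4}$$

The bound does not depend on the positive lower bound for $a$.

**Proof.** Let $L$ be a large power of $2$, and put
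$$y=L^{-\nu},\qquad q=y/100,\qquad n=\lfloor1/q\rfloor.$$
After $L$ is fixed, choose $\delta$ with $\delta^2\le L^{-2-\nu}$ and $C_d\delta<y/8$, where $C_d$ is the dimensional constant in (5) below.

Call a box $Q$ of scale $r$ *quiet* if $m(Q)<\delta r^{2+\nu}$ and $A(Q^+)<r^{2\nu}$. A *certificate* for $Q=[s,s+r^2]\times I$ is a $[0,1]$-valued martingale
$$N_t=q+\sum_k\int_0^tH^k_\tau\,dM_\tau(\varphi_k)$$
with these properties:

* the sum is finite, each $\varphi_k$ is supported in $I$, and each predictable $H^k$ vanishes outside $[s,s+r^2]$;
* $N_{s+r^2}=0$ almost surely on $G\cap\{Q\text{ is quiet}\}$.

We claim that every dyadic box in $Q_0$ of scale at most $r_0$ has a certificate. The construction will not involve $G$, so $G$ need not be adapted.

The claim implies (4). Take $(R/r_0)^2$ dyadic boxes of scale $r_0$ in $Q_0$ with distinct time intervals, and let $N^i$ be their certificates. Then $\prod_i(1-N^i)$ is a nonnegative martingale whose initial value is the right side of (4). Its final value is $1$ on the event in (4).

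We prove the claim by induction on the scale. If $a\ge a_->0$, then (N2) gives $A(Q)\ge ca_-^2r^{2+2d-\alpha}$. This exceeds $r^{2\nu}$ for all sufficiently small $r$. At these scales no box is quiet, and $N\equiv q$ is a certificate.

Now let $Q=[s,s+r^2]\times I$, and assume the claim at scale $r/L$. Put $s'=s+r^2/2$ and $F=G\cap\{Q\text{ is quiet}\}$.

*Step 1: the local mass martingale.* Choose a smooth $\varphi$ supported in $I$, with $0\le\varphi\le1$, $\varphi=1$ on $\frac12I$, and $|\Delta\varphi|\le Cr^{-2}$. On $[s,s+r^2]$ define the local martingale
$$X_t=r^{-\nu}\Big(w_t(\varphi)-\tfrac12\int_s^tw_\tau(\Delta\varphi)\,d\tau\Big),$$
with brackets counted from time $s$. Directly from this formula,
$$r^{-2}\int_s^{s+r^2}|X_t|\,dt\le C_d\,r^{-2-\nu}m(Q). \tag{5}$$
Also $\langle X\rangle_{s+r^2}\le r^{-2\nu}A(Q)$ by (N1). Hence, on $F$,
$$\langle X\rangle_{s+r^2}<1,\qquad\text{and}\qquad |X_t|<y/4\ \text{ for some }t\in[s',s+r^2]. \tag{6}$$

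*Step 2: combining smaller certificates.* Choose $n$ distinct dyadic boxes $Q_i$ of scale $r/L$ with $Q_i^+\subset[s,s']\times\frac12I$. Require that any two with the same time interval be at spatial distance at least $\Lambda r/L$. There is room for $cL^{d+2}$ such boxes. Since $n\le100L^\nu$ and $\nu<d+2$, the choice is possible for large $L$.

Let $N^i$ be their certificates. With $b=\frac{2d+1}{2d+2}$, put
$$P^{ij}=\begin{cases}(N^i+q)^b(N^j+q)^b,&\text{if $Q_i,Q_j$ have the same time interval},\\ N^iN^j,&\text{otherwise},\end{cases}$$
and
$$T=\sum_iN^i-\sum_{i<j}P^{ij}.$$
In the second case $P^{ij}$ is a martingale. In the first case, write $d\xi^i=dN^i/(N^i+q)$. By Itô's formula the drift of $P^{ij}$ is
$$bP^{ij}\Big(b\,d\langle\xi^i,\xi^j\rangle-\tfrac{1-b}2\big(d\langle\xi^i\rangle+d\langle\xi^j\rangle\big)\Big).$$
This is nonpositive by (N3), because $b/(2d+1)=1-b$. (The computation is that of Neveu's proof of hypercontractivity [14].) Thus $T$ is a submartingale.

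Since $P^{ij}\ge N^iN^j$, we have
$$T\le\sum_iN^i-\sum_{i<j}N^iN^j\le1.$$
For the last inequality, the expression is affine in each variable, and at a vertex of $[0,1]^n$ it equals $k-\binom k2\le1$ for some integer $k$.

The value $T_s$ is deterministic, and
$$T_s\ge nq-\tfrac12(nq)^2-nL^d(2q)^{2b}.$$
As $L\to\infty$ we have $nq\to1$. The last term is at most $4L^{d-\nu d/(d+1)}$, which tends to zero because $\nu>d+1$. Fix $L$ so large that $T_s\ge3/8$.

On $F$ we have $m(Q_i)<\delta r^{2+\nu}\le\delta^{-1}(r/L)^{2+\nu}$. So by (C), any $Q_i$ that is not quiet has $A(Q_i^+)\ge(r/L)^{2\nu}$. By (N1) this forces $\langle X\rangle_{s'}\ge y^2$. If instead all the $Q_i$ are quiet, then all $N^i_{s'}$ vanish and $T_{s'}\le0$. In either case,
$$T_{s'}\le y^{-2}\langle X\rangle_{s'}\qquad\text{on }F. \tag{7}$$

*Step 3: reaching level $y/2$.* Let $\zeta=\inf\{t\ge s:|X_t|\ge y/2\}\wedge s'$. Let $T^\circ\le T$ be the martingale part of $T$, started at $T_s$. Define the local martingale
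$$V_t=T^\circ_{t\wedge\zeta}-\tfrac14+y^{-2}\big(X_{t\wedge\zeta}^2-X_s^2-\langle X\rangle_{t\wedge\zeta}\big).$$
Its initial value is deterministic and at least $1/8$. We always have $X_{t\wedge\zeta}^2-X_s^2\le y^2/4$, so
$$V_t\le T_{t\wedge\zeta}-y^{-2}\langle X\rangle_{t\wedge\zeta}\le1.$$
Stop $V$ at its first zero, keeping the same name. It is now a $[0,1]$-valued martingale, constant after $\zeta$. If $|X_\zeta|<y/2$, then $\zeta=s'$. So by (7), the final value of $V$ is zero on $F\cap\{|X_\zeta|<y/2\}$.

*Step 4: gambler's ruin.* Put
$$U_t=\tfrac y4+\operatorname{sgn}(X_\zeta)(X_t-X_{t\wedge\zeta}),\qquad Y_t=e^{(\langle U\rangle_t-1)/2}\sin U_t.$$
Stop $Y$ when it hits zero or when $\langle U\rangle$ reaches $1$. By Itô's formula, $Y$ is a $[0,1]$-valued martingale, constant before $\zeta$.

On $F\cap\{|X_\zeta|\ge y/2\}$, (6) shows that $U$ becomes negative while $\langle U\rangle<1$. The final value of $Y$ is therefore zero on this event.

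Since $\langle V,Y\rangle=0$, the product $VY$ is a $[0,1]$-valued martingale. Its final value is zero on $F$. Its initial value is deterministic, and
$$V_sY_s\ge\tfrac18e^{-1/2}\sin(y/4)\ge q.$$
It is a stochastic integral with respect to $M(\varphi)$ and the $N^i$. Hence $N=qVY/(V_sY_s)$, extended constantly outside $[s,s+r^2]$, is a certificate for $Q$. ∎

**Corollary 4.** *Let $(w^\varepsilon,a^\varepsilon)$, $0<\varepsilon\le1$, be admissible pairs with $a^\varepsilon\le C(|w^\varepsilon|+\varepsilon)^\gamma$, and fix $\nu\in(d+1,d+2)$. Suppose that for every $p>0$ there is $r_0>0$, independent of $\varepsilon$, such that with probability at least $1-p$, (C) holds for all dyadic boxes in $Q_0$ of scale at most $r_0$.*

*Then every limit in law of $w^\varepsilon$ as $\varepsilon\to0$, for locally uniform convergence, is almost surely not identically zero on $Q_0^+$.*

**Proof.** Decrease $r_0$ so that the right side of (4) is at most $p$. There is $c>0$ such that $\varepsilon<c$ and $\sup_{Q_0^+}|w^\varepsilon|<c$ together imply both inequalities inside the probability in (4). Thus $\mathbb P(\sup_{Q_0^+}|w^\varepsilon|<c)\le2p$ for $\varepsilon<c$. The event is open, so the bound passes to the limit. Finally, $p$ is arbitrary. ∎

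## 3. Proof of Theorem 1

Fix $\beta\in(\gamma\vee\frac12,\frac34)$, and choose
$$\theta=\gamma/7,\qquad 0<\eta<\min\{\theta/7,\ (\beta-\gamma)/10\}.$$
In particular $\eta<1/60$. Since $4\beta<3$, we can also fix $\nu\in(14/5,3)$ with
$$3+2\beta(\nu-1)<2\nu. \tag{8}$$

### 3.1. The coefficient

We first check that (3) satisfies (2). The upper Hölder bound follows by splitting the series at $2^k\approx|J|^{-1}$.

For the lower bound, take a Schwartz function $\chi$ such that $\int\chi(x)e^{i\xi x}dx$ is supported in $(\frac12,2)$ and equals $1$ at $\xi=1$. Then for all $z$, $k\ge0$ and $N\ge1$,
$$\tfrac{c_0}2\,2^{-k\gamma}=\Big|\int\big(\sigma(z+2^{-k}x)-\sigma(z)\big)\chi(x)dx\Big|\le\|\chi\|_1\operatorname{osc}_{[z-N2^{-k},\,z+N2^{-k}]}\sigma+C2^{-k\gamma}\int_{|x|>N}|x|^\gamma|\chi(x)|dx.$$
For a large fixed $N$ the last term can be absorbed on the left. This gives (2).

Now let $\sigma$ be any function satisfying (2). It is globally $\gamma$-Hölder.

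**Lemma 5.** *There are $C_1,c_1>0$ such that, for $0<|h|\le1/C_1$, every closed interval of length $C_1|h|$ contains a point $z$ with $|\sigma(z)-\sigma(z-h)|\ge c_1|h|^\gamma$.*

**Proof.** Choose $C_1$ with $c_\sigma C_1^\gamma\ge2C_\sigma$. The interval contains two points at which the values of $\sigma$ differ by at least $2C_\sigma|h|^\gamma$. Starting from the appropriate one, walk towards the other in steps of $-h$ until the remaining distance is less than $|h|$. There are at most $C_1$ steps, and the remaining distance accounts for a change of at most $C_\sigma|h|^\gamma$. So some step changes $\sigma$ by at least $C_\sigma|h|^\gamma/C_1$. ∎

### 3.2. Local structure of one solution

Let $p_t$ be the heat kernel and $Z(t,x)=\int_0^t\!\int p_{t-s}(x-z)W(ds,dz)$. Use the parabolic distance $\operatorname{dist}((t,x),(t',x'))=|t-t'|^{1/2}+|x-x'|$. Put
$$E(t,x,y)=u(t,y)-u(t,x)-\sigma(u(t,x))\big(Z(t,y)-Z(t,x)\big).$$

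**Lemma 6.** *There is an almost surely finite $K$ such that the following hold throughout $Q_0^+$.*

*(a) Both $u$ and $Z$ are $(\frac12-\eta)$-Hölder for the parabolic distance, with constant $K$.*

*(b) $|E(t,x,y)|\le K|x-y|^{1/2+\theta}$.*

*(c) $\operatorname{osc}_Ju(t,\cdot)\ge K^{-1}|J|^{1/2+\eta}$ for every time $t$ and spatial interval $J$.*

For Lipschitz $\sigma$, local linearizations such as (b) are well known; see [5].

**Proof.** (a) Since $\sigma$ and $u_0$ are bounded, the Burkholder–Davis–Gundy (BDG) inequality gives the standard estimate
$$\|u(t,x)-u(t',x')\|_{L^m(\Omega)}\le C_m\operatorname{dist}((t,x),(t',x'))^{1/2} \tag{9}$$
for all $m\ge2$ and for times in a compact subset of $(0,\infty)$. The same holds for $Z$. Kolmogorov's criterion gives (a).

(b) Let $\ell=|x-y|$ be small, and put $g(s,z)=p_{t-s}(y-z)-p_{t-s}(x-z)$. Then
$$\int_0^t\!\!\int g^2\le C\ell,\qquad \int_0^{t-\ell}\!\!\int g^2+\int_{t-\ell}^t\int_{|z-x|>\ell^{1/3}}g^2\le C\ell^{3/2}.$$
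These follow from $\|p_\tau\|_2^2\le C\tau^{-1/2}$, $\|\partial_xp_\tau\|_2^2\le C\tau^{-3/2}$ and Gaussian tails. With $\sigma_*=\sigma(u(t-\ell,x))$, the mild equation gives
$$\begin{aligned}E(t,x,y)={}&\big[p_t*u_0(y)-p_t*u_0(x)\big]+\Big[\int_0^{t-\ell}\!\!\int g\,\sigma(u)\,dW-\sigma_*\int_0^{t-\ell}\!\!\int g\,dW\Big]\\&+\int_{t-\ell}^t\!\int g\,(\sigma(u)-\sigma_*)\,dW+\big(\sigma_*-\sigma(u(t,x))\big)\big(Z(t,y)-Z(t,x)\big).\end{aligned}$$
By (9), $\|\sigma(u(s,z))-\sigma_*\|_{L^m}\le C_m\ell^{\gamma/6}$ for $s\in[t-\ell,t]$ and $|z-x|\le\ell^{1/3}$. By the BDG, Minkowski and Hölder inequalities, the first two terms have $L^m$ norms $O(\ell)$ and $O(\ell^{3/4})$, and the last two have norms $O(\ell^{1/2+\gamma/6})$. Hence
$$\|E(t,x,y)\|_{L^m}\le C_m\ell^{1/2+\gamma/6}.$$

For each $k$ take a grid in $Q_0^+$ of parabolic mesh $2^{-Nk}$, where $N\ge4/\gamma$ is fixed. Its size is polynomial in $2^k$. Since $\theta<\gamma/6$, Markov's inequality with large $m$ and Borel–Cantelli show that, for all large $k$,
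$$|E(t,x,y)|\le2^{-k(1/2+\theta)}$$
at all grid triples with $|x-y|\le2^{1-k}$. By (a), $E$ is Hölder of order $\gamma/4$, so moving to the nearest grid triple costs $O(2^{-k})$. This proves (b).

(c) Fix $n$, and let $x_j=x_0+j\ell/n$ for $0\le j\le n$. Put $\mu=\sum_jc_j\delta_{x_j}$. The spectral density of $Z(t,\cdot)$ is a constant multiple of $(1-e^{-t\xi^2})/\xi^2$. For the times under consideration this is at least $c/(1+\xi^2)$. Therefore
$$\operatorname{Var}\sum_jc_jZ(t,x_j)\ge c\|\mu\|_{H^{-1}}^2\ge c\,\frac\ell n\sum_jc_j^2.$$
For the last inequality, test $\mu$ against the piecewise linear function that equals $c_j$ at $x_j$ and vanishes outside $[x_0-\ell/n,x_n+\ell/n]$. Its squared $H^1$ norm is at most $C(n/\ell)\sum c_j^2$.

So the Gaussian vector $(Z(t,x_j)-Z(t,x_0))_{1\le j\le n}$ has density at most $C_n\ell^{-n/2}$. Consequently
$$\mathbb P\big(\operatorname{osc}_{[x_0,x_0+\ell]}Z(t,\cdot)\le\ell^{1/2+\eta}\big)\le C_n\ell^{n\eta}.$$
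Take $n$ large and apply Borel–Cantelli to the dyadic intervals of length $2^{-k}$ and the grid times above. Use (a) to pass to all times. Every interval contains a dyadic interval of at least a quarter of its length, so (c) holds for $Z$.

Finally, (b) gives $\operatorname{osc}_Ju\ge\sigma_-\operatorname{osc}_JZ-K|J|^{1/2+\theta}$. Since $\eta<\theta$, (c) follows for small intervals. It extends to all intervals by monotonicity, after increasing $K$. ∎

### 3.3. Coupling of noise

View noises as Brownian sheets. Let $\pi(W,\cdot)$ be the conditional law of the given solution given its noise. Take independent white noises $\overline W,B,\widetilde B$. For $0\le\varepsilon\le1$ put
$$W=\sqrt{1-\tfrac{\varepsilon^2}2}\;\overline W+\tfrac\varepsilon{\sqrt2}B,\qquad \widetilde W=\sqrt{1-\tfrac{\varepsilon^2}2}\;\overline W+\tfrac\varepsilon{\sqrt2}\widetilde B.$$
Given these noises, sample $u\sim\pi(W,\cdot)$ and $v\sim\pi(\widetilde W,\cdot)$ independently.

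As in the argument of Yamada and Watanabe [17], both are solutions in the filtration generated by $(u,v,W,\widetilde W)$. Indeed, if a bounded function $f$ depends only on the path up to time $t$, then $\pi f(W)$ depends only on $W$ up to time $t$. This is because, for the given solution, the future noise is independent of the joint past. Conditioning on $(W,\widetilde W)$ then shows that the future increments of $(W,\widetilde W)$ are independent of the past of all four processes. The mild equations hold because $(u,W)$ and $(v,\widetilde W)$ each have the law of the given solution. For $\varepsilon=0$ we obtain the pair in Theorem 1.

**The law of $(u,v)$ is continuous at $\varepsilon=0$.** For any bounded measurable $\Phi$, both $\Phi(W)$ and $\Phi(\widetilde W)$ tend to $\Phi(\overline W)$ in $L^2$. This is clear for continuous $\Phi$. It follows in general by $L^2$ approximation, since the three noises have the same law. Thus for bounded measurable $f,g$,
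$$\mathbb E[f(u)g(v)]=\mathbb E[\pi f(W)\,\pi g(\widetilde W)]\longrightarrow\mathbb E[\pi f(\overline W)\,\pi g(\overline W)].$$
The marginal laws are fixed, so the joint laws are tight. They therefore converge to the law at $\varepsilon=0$.

For $\varepsilon>0$, put $w=u-v$ and define $a\ge0$ by
$$a^2=(\sigma(u)-\sigma(v))^2+\varepsilon^2\sigma(u)\sigma(v).$$
The noises have correlation $1-\varepsilon^2/2$, so the weak form of (1) shows that $(w,a)$ is admissible. Moreover,
$$\sigma_-\varepsilon\le a\le C(|w|+\varepsilon)^\gamma.$$

It remains to verify the hypothesis on (C) in Corollary 4. Let $Z,\widetilde Z$ be the linear solutions driven by $W,\widetilde W$. The field $Z'=(Z-\widetilde Z)/\varepsilon$ has the same law as $Z$.

For a deterministic $K$, let $G$ be the event that the bounds of Lemma 6 hold with constant $K$ for both $(u,Z)$ and $(v,\widetilde Z)$, and that (a) holds for $Z'$. Each of these three events has a probability independent of $\varepsilon$. Given $p>0$, we can therefore fix $K$ with $\mathbb P(G)\ge1-p$ for all $\varepsilon$.

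From now on we work on $G$. All constants, including those in $O(\cdot)$ and $o(\cdot)$, are deterministic and independent of $\varepsilon$.

### 3.4. A small difference generates noise

**Lemma 7.** *There is $h_0>0$ with the following property. Let $(t,x)\in Q_0$ and $h=|w(t,x)|$, and suppose that $h\le h_0$ and $h^\gamma>\varepsilon$. Put $\ell=h^{2-10\eta}$ and $J=[x,x+\ell]$. Then*
$$\tfrac h2\le|w(t,\cdot)|\le2h\ \text{ on }J,\qquad \int_Ja(t,y)^2dy\ge\ell\,h^{2\beta}.$$

**Proof.** We suppress $t$. For $y\in J$, Lemma 6(b) gives
$$\begin{aligned}w(y)-w(x)={}&\big(\sigma(u(x))-\sigma(v(x))\big)\big(Z(y)-Z(x)\big)\\&+\varepsilon\,\sigma(v(x))\big(Z'(y)-Z'(x)\big)+O(\ell^{1/2+\theta}).\end{aligned}$$
Since $\varepsilon<h^\gamma$, it follows that
$$|w(y)-w(x)|\le C\big(h^\gamma\ell^{1/2-\eta}+\ell^{1/2+\theta}\big)\le C\big(h^{1+\gamma-7\eta}+h^{1+\theta-5\eta}\big)=o(h). \tag{10}$$
This proves the first assertion.

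By Lemma 6(c), the interval $u(J)$ has length at least $K^{-1}h^{1-3\eta}$, which exceeds $C_1h$ for small $h$. By Lemma 5, some $y_0\in J$ satisfies
$$\big|\sigma(u(y_0))-\sigma\big(u(y_0)-w(x)\big)\big|\ge c_1h^\gamma.$$
Let $y\in J$ with $|y-y_0|\le h^{2+10\eta}$. Since $(2+10\eta)(\frac12-\eta)>1$, Lemma 6(a) gives $u(y)=u(y_0)+o(h)$. By (10), also $v(y)=u(y_0)-w(x)+o(h)$. The Hölder continuity of $\sigma$ now gives
$$a(y)\ge|\sigma(u(y))-\sigma(v(y))|\ge\tfrac12c_1h^\gamma.$$
These points $y$ fill at least a fraction $h^{20\eta}$ of $J$. Since $2\gamma+20\eta<2\beta$, the second assertion follows for small $h$. ∎

### 3.5. Verification of (C)

Let $Q=[s,s+r^2]\times I\subset Q_0$, with $r$ small and $\delta r^{2+\nu}\le m(Q)\le\delta^{-1}r^{2+\nu}$.

First we show that $|w|\le r^{3/5}$ on $Q$. By Lemma 6(a), $w$ is $\frac37$-Hölder. If $|w|>r^{3/5}$ at a point of $Q$, then $|w|\ge r^{3/5}/2$ within parabolic distance $cr^{7/5}$ of that point. This gives
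$$m(Q)\ge c\,r^{3/5}(r^{7/5})^3=c\,r^{24/5}.$$
For small $r$ this contradicts the upper bound on $m(Q)$, because $2+\nu>24/5$.

Fix $t\in[s,s+r^2]$. Put $\ell(x)=|w(t,x)|^{2-10\eta}$ and $S=\{x\in I:|w(t,x)|^\gamma>\varepsilon\}$. For $x\in I$ we have $\ell(x)\le r^{11/10}\le r$. Lemma 7 and Fubini's theorem give
$$\int_S|w|^{2\beta}dx\le\int_{3I}a(t,y)^2\Big(\int_S\frac{1_{\{x\le y\le x+\ell(x)\}}}{\ell(x)}\,dx\Big)dy.$$
Whenever the indicator is nonzero, Lemma 7 gives $\ell(y)/4\le\ell(x)\le4\ell(y)$. The inner integral is therefore at most $16$.

On $I\setminus S$ we have $|w|^{2\beta}\le|w|^{2\gamma}\le\varepsilon^2\le a^2/\sigma_-^2$. Integrate in $t$, and use Jensen's inequality, which applies because $2\beta>1$:
$$A(Q^+)\ge c\iint_Q|w|^{2\beta}\ge c\,r^3\big(m(Q)/r^3\big)^{2\beta}\ge c\,\delta^{2\beta}r^{3+2\beta(\nu-1)}.$$
By (8), this is at least $r^{2\nu}$ for $r\le r_0$, where $r_0$ does not depend on $\varepsilon$. Thus (C) holds on $G$.

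By Corollary 4 and §3.3, at $\varepsilon=0$ the difference $u-v$ is almost surely not identically zero on $Q_0^+$. There are countably many choices of $Q_0$, and every nonempty open set contains some $Q_0^+$. Hence $\{u\ne v\}$ is almost surely dense. A strong solution would coincide with its conditionally independent copy, so none exists. ∎

## 4. Proof of Theorem 2

For $0<\varepsilon\le1$, let $w=w^\varepsilon$ solve (1) with $u_0=0$ and the Lipschitz coefficient $\sigma_\varepsilon(z)=(|z|\vee\varepsilon)^\gamma$; see [4]. Put $a=\sigma_\varepsilon(w)$. Then $(w,a)$ is admissible and $a\le(|w|+\varepsilon)^\gamma$.

We use the standard compactness fact behind weak existence [13, proof of Theorem 1.2]. If Lipschitz coefficients have a common linear growth bound and converge locally uniformly, then their solutions are tight in $C(\mathbb R_+,C_{\rm tem})$, and every limit point solves the limiting equation. It therefore suffices to check the hypothesis on (C) in Corollary 4, for each $Q_0$.

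Put $\lambda=1-\alpha/2$ and $\kappa=\lambda/(1-\gamma)$. The assumption on $\gamma$ says exactly that $\kappa<2$. Choose $\nu\in(d+1,d+2)$ and $\eta>0$ with
$$(d+\kappa)(1+2\eta)<\nu.$$
For dyadic $r$ put
$$h=r^{\kappa(1+\eta)},\qquad\ell=r^{1+2\eta},\qquad\text{so that}\quad\ell^\lambda=r^{\lambda\eta}h^{1-\gamma}.$$

**The event $G$.** Given $p>0$, use tightness to choose $K$ with $\mathbb P(\sup_{Q_0^+}|w|>K)\le p/2$ for all $\varepsilon$.

For each small dyadic $r$, tile space-time by boxes $P$ of scale $\ell$. For each tile meeting $Q_0^+$ and each level $H=2^kh\le2K$ with $k\ge1$, define
$$\Psi_{P,H}(t,x)=\int_0^t\!\!\int p_{t-\tau}(x-z)\,1_{P^+}(\tau,z)\,\big(a(\tau,z)\wedge H^\gamma\big)\,W(d\tau,dz).$$
After parabolic rescaling to unit size, this is $H^\gamma\ell^\lambda$ times the stochastic convolution of a predictable field bounded by $1$. The BDG inequality and Kolmogorov's criterion give, for every $m\ge2$,
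$$\big\|\sup\nolimits_{P^+}|\Psi_{P,H}|\big\|_{L^m}\le C_mH^\gamma\ell^\lambda\le C_mH\,r^{\lambda\eta}.$$
The number of pairs $(P,H)$ is polynomial in $1/r$. Take $m$ large and use a union bound. We obtain $r_0$, independent of $\varepsilon$, such that the event
$$G=\Big\{\sup_{Q_0^+}|w|\le K,\ \text{ and }\ \sup_{P^+}|\Psi_{P,H}|\le\tfrac H{20}\ \text{ for all dyadic }r\le r_0\text{ and all }(P,H)\Big\}$$
has probability at least $1-p$.

Work on $G$. Let $Q\subset Q_0$ be a dyadic box of scale $r\le r_0$ with $m(Q)\ge\delta r^{2+\nu}$. We show that $A(Q^+)\ge r^{2\nu}$, decreasing $r_0$ independently of $\varepsilon$ where needed.

**Case 1: $\sup_Q|w|<h$.** Then $a\ge h^{\gamma-1}|w|$ on $Q$. By (N2) and Cauchy–Schwarz in time,
$$A(Q)\ge c\,r^{-\alpha-2}\big(h^{\gamma-1}m(Q)\big)^2\ge c\,\delta^2r^{2\nu-2\lambda\eta}\ge r^{2\nu}.$$

**Case 2: $\sup_Q|w|\ge h$.** We claim that $a\ge(h/2)^\gamma$ on some box of scale $c\ell$ inside $Q^+$. This is clear if $\varepsilon\ge h$, so assume $\varepsilon<h$.

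Choose $z_0\in Q$ with $|w(z_0)|\ge h$. Given a point $z_k$ with $|w(z_k)|\ge2^kh$, let $P_k$ be a tile containing it. If $|w|>2^{k+1}h$ somewhere on $P_k^+$, take such a point as $z_{k+1}$. Otherwise stop.

Since $\ell\log(K/h)=o(r)$, all the sets $P_k^+$ with $k\le\log_2(K/h)+1$ lie in $Q^+$. There $|w|\le K$, so the procedure stops at some $k\le\log_2(K/h)$. We obtain a tile $P$, a point $z\in P$ and a level $H=2^{k+1}h\le2K$ such that
$$P^+\subset Q^+,\qquad|w(z)|\ge H/2,\qquad\sup_{P^+}|w|\le H.$$
In particular, $a\le H^\gamma$ on $P^+$.

For each fixed pair $(P,H)$ and each smooth $\psi$ supported in the interior of $P^+$,
$$\iint(w-\Psi_{P,H})\big(-\partial_t-\tfrac12\Delta\big)\psi=\iint\psi\,(a-a\wedge H^\gamma)\,dW.$$
The right side vanishes almost surely on the event $\{a\le H^\gamma\text{ on }P^+\}$, because its bracket does. Apply this to a countable dense family of $\psi$ and to all of the countably many pairs $(P,H)$. For the selected pair, it follows that $w-\Psi_{P,H}$ solves the heat equation in the interior of $P^+$.

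This function is bounded by $2H$ on $P^+$. By interior derivative estimates, it oscillates by at most $H/10$ on a box of scale $c\ell$ that contains $z$ and lies in $P$. On that box,
$$|w|\ge\tfrac H2-\tfrac H{10}-2\cdot\tfrac H{20}\ge\tfrac h2.$$
This proves the claim.

By (N1), (N2) and the identity $\gamma\kappa+\lambda=\kappa$,
$$A(Q^+)\ge c\,h^{2\gamma}\ell^{2+2d-\alpha}\ge c\,r^{2(d+\kappa)(1+2\eta)}\ge r^{2\nu}.$$

Thus (C) holds on $G$. Apply Corollary 4 to the countably many boxes $Q_0$. Every limit point of $w^\varepsilon$ is then a solution that is almost surely nonzero on a dense open set. ∎
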